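# Remarks on automatic continuity for factors with property Γ

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that if $M$ is a $II_1$ factor with property $\Gamma$, then every homomorphism from its unitary group into a separable topological group is continuous. We also prove that the first $L^2$-Betti number of $M$, in the algebraic sense of Connes and Shlyakhtenko, is zero. No tensor splitting of $M$ is assumed. Both results come from an exact decomposition of bounded length, in the spirit of Pisier's estimate of the length of such factors.

---

A topological group has *automatic continuity* if every homomorphism from it into a separable (Hausdorff) topological group is continuous. This is known for the measure preserving transformations of $[0,1]$ ([KT], [BBM]) and for the unitary group of $\ell_2$ ([Ts], see also [Sab]). Let $M$ be a $II_1$ factor with trace $\tau$, and give its unitary group $U(M)$ the topology of $\|x\|_2=\tau(x^*x)^{1/2}$. For $M$ separable, Dowerk and Thom [DT] proved that homomorphisms from the projective unitary group are continuous when the target is Polish and has a basis of conjugation invariant neighborhoods of $1$. Their work left general targets open.

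A *symmetry* is a self-adjoint unitary. By Dixmier [D], $M$ has property $\Gamma$ iff, for every finite subset of $M$ and every $\varepsilon>0$, some symmetry $Z$ of trace zero satisfies $\|Zx-xZ\|_2<\varepsilon$ on that subset. Our main result is the following.

**Theorem 1.** *If $M$ is a $II_1$ factor with property $\Gamma$, then $U(M)$ has automatic continuity.*

There is a closely related linear problem. Let $E$ be the algebra of operators affiliated with $M\bar\otimes M^{op}$. It is an $M$-bimodule for $x\cdot\xi\cdot y=(x\otimes y^{op})\xi$. Thom [Th] showed that the Betti number $\beta_1^{(2)}(M)$ of [CS] is the dimension of the module of *all* derivations $M\to E$ modulo the inner ones. Derivations that are continuous from the norm to the measure topology are inner, by [AK] for factors with property $\Gamma$ and by [PV] in general. These results do not determine $\beta_1^{(2)}(M)$, because discontinuous derivations may exist.

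**Theorem 2.** *If $M$ is a $II_1$ factor with property $\Gamma$, then every derivation $\delta:M\to E$ is inner. Hence $\beta_1^{(2)}(M)=0$.*

**Remark 3.** (i) The predual of $M$ need not be separable, and $M$ need not absorb the hyperfinite factor. In particular, both theorems apply to factors such as that of Dixmier and Lance [DL], in which nontrivial central sequences exist but all commute.

(ii) The hypothesis cannot be omitted from either theorem. Huang, Kudaybergenov, Sukochev and Yan [HKSY] have constructed an outer derivation $\delta:M\to E$ for $M=L(\mathbb F_2)$. It is discontinuous by [PV], so $u\mapsto(\delta(u)\cdot u^*,u)$ is a discontinuous homomorphism into the Polish group $E\rtimes U(M)$.

Our method comes from Pisier's proof in [P] that factors with property $\Gamma$ have length at most $5$. There, a matrix algebra whose *diagonal* almost commutes with the given operators is used to replace a long sum by a product with a fixed number of factors (Lemmas 5 and 14, Sublemma 19). An error that is small in $L_2$ is then split into a part of small norm and a part of small support (Lemma 11).

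For the length, an approximate factorization suffices. Here we have no continuity, so we need an exact one, with the same coefficients for a whole sequence. This is Theorem 6 below. We begin with its finite dimensional part.

For a finite set $F$, let $Q_F=M_2(\mathbb C)^{\otimes F}$ and let $D_F$ be its diagonal subalgebra. We denote by $X_q$ and $Z_q$ the matrices $\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $\begin{pmatrix}1&0\\0&-1\end{pmatrix}$ placed in position $q$. We view $Q_F$ and $Q_T$ as subalgebras of $Q_{F\cup T}$.

**Lemma 4.** *Let $F,T$ be disjoint nonempty finite sets with $|T|=|F|+2^{|F|}$. There are unitaries $w_1,\dots,w_5$ in $Q_{F\cup T}$ such that*
$$Q_F\otimes D_T\subset\sum_{\nu=1}^5 w_\nu Q_Tw_\nu^*.$$

If $D_T$ were replaced by the scalars, a single flip would do. No single conjugation works here, since the left side contains projections of rank one and $Q_T$ does not. Identity (1) below is an operator form of the partition of the edges of a cube into large induced matchings (compare [FLN]).

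**Proof.** Split $T=T'\cup T''$ with $|T'|=|F|$. Index the minimal projections of $D_F$ as $(p_q)_{q\in T''}$. Put $\Delta=D_{F\cup T''}$ and
$$\mathbf X=\sum_{q\in T''}p_qX_q,\qquad \mathbf Z=\sum_{q\in T''}p_qZ_q,\qquad \mathbf W=(\mathbf X+\mathbf Z)/\sqrt2 .$$
These are symmetries, with $\mathbf{XZ}=-\mathbf{ZX}$ and $\mathbf{WXW}=\mathbf Z$.

Let $f=\sum p_qf_q\in\Delta$, where $f_q\in D_{T''}$. Set $\beta=\frac12\sum f_qX_q\in Q_{T''}$. Then $\beta-Z_q\beta Z_q=f_qX_q$ for each $q$, whence
$$\beta-\mathbf Z\beta\mathbf Z=f\mathbf X. \tag{1}$$
Suppose that $g\in\Delta$ satisfies $\mathbf Xg\mathbf X=-g$. Then $f=g\mathbf Z$ belongs to $\Delta$ and commutes with $\mathbf X$ and $\mathbf Z$. Thus $g=\mathbf W(f\mathbf X)\mathbf W$, and (1) gives
$$g\in \mathbf WQ_{T''}\mathbf W+\mathbf{WZ}\,Q_{T''}\,\mathbf{ZW}. \tag{2}$$

Now $\Delta$ is the algebra of functions on $\{0,1\}^{F\cup T''}$, and $\mathbf X$ is the permutation matrix of an involution $\iota$ without fixed points. So (2) applies to every function that is odd for $\iota$.

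Arrange the orbits of $\iota$ along a circle and join consecutive ones. This gives a second involution $\iota'$ without fixed points such that $\iota$ and $\iota'$ together act transitively. We have $\iota'=\pi\iota\pi^{-1}$ for some permutation $\pi$. A function orthogonal to all $\iota$-odd and all $\iota'$-odd functions is invariant under both involutions, hence constant. Therefore
$$\Delta\subset\sum_{\nu=1}^5w'_\nu Q_{T''}w_\nu'^*,\qquad (w'_\nu)=(1,\ \mathbf W,\ \mathbf{WZ},\ \pi\mathbf W,\ \pi\mathbf{WZ}).$$
Tensor this inclusion with $Q_{T'}$ and conjugate it by the flip $\sigma$ that exchanges $F$ and $T'$. We obtain the lemma with $w_\nu=\sigma w'_\nu$. ∎

From now on we set $k=5\cdot3^4$.

**Corollary 5.** *Let $F,T$ be as in Lemma 4 and let $\varepsilon>0$. There are unitaries $v_1,\dots,v_k$ in $Q_{F\cup T}$ with $\|v_\nu-1\|\le\varepsilon$, and a constant $C=C(|F|,\varepsilon)$, with the following property.*

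*Let $A$ be a $C^*$-algebra containing $Q_{F\cup T}$ unitally. Every $y\in A$ that commutes with $D_T$ can be written as*
$$y=\sum_{\nu=1}^kv_\nu\beta_\nu v_\nu^*,\qquad\|\beta_\nu\|\le C\|y\|.$$
*Here each $\beta_\nu\in A$ commutes with $Q_F$, and also with every element of $Q_{F\cup T}'\cap A$ that commutes with $y$.*

**Proof.** We may assume that the $w_\nu$ have determinant $1$. Such a unitary matrix is a product of four symmetries [R]. Indeed, in a basis of eigenvectors it equals $(gcg^*)c^*$, where $g$ is a diagonal unitary and $c$ is the cyclic shift, and $c$ is a product of two involutive permutations.

For a symmetry $\sigma$ and a small $\theta>0$ we have
$$e^{i\theta\sigma}ye^{-i\theta\sigma}+e^{-i\theta\sigma}ye^{i\theta\sigma}=2\cos^2\theta\;y+2\sin^2\theta\;\sigma y\sigma .$$
So each $\mathrm{Ad}\,w_\nu$ is a linear combination of $3^4$ maps $\mathrm{Ad}\,v$ with $\|v-1\|\le4\theta$. Taking $4\theta\le\varepsilon$, we get $Q_F\otimes D_T\subset\sum_1^kv_\nu Q_Tv_\nu^*$. Choose linear maps $S_\nu:Q_F\otimes D_T\to Q_T$ such that $y=\sum v_\nu S_\nu(y)v_\nu^*$, and let $C=\max\|S_\nu\|_{cb}$.

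Finally, $A=Q_{F\cup T}\otimes N$ with $N=Q_{F\cup T}'\cap A$, and the commutant of $D_T$ in $A$ is $Q_F\otimes D_T\otimes N$. We take $\beta_\nu=(S_\nu\otimes \mathrm{id}_N)(y)$. The last assertion holds because $S_\nu\otimes\mathrm{id}_N$ is an $N$-bimodule map. ∎

Let $A$ be a unital $C^*$-algebra containing a sequence $(Q_q)_{q\ge1}$ of mutually commuting unital copies of $M_2(\mathbb C)$. We keep the notation $Q_F,D_F,X_q,Z_q$. For $I\subset\mathbb N$ we put
$$A^I=\{x\in A:\ xZ_q=Z_qx\ \text{ for all }q\in I\}.$$
We call the sequence *adapted* if $\bigcup_sA^{(s,\infty)}$ is norm dense in $A$. Note that nothing is required of the commutators with the $X_q$.

**Theorem 6.** *There are universal constants $\Lambda_1,\Lambda_2,\dots$ with the following property. Let $A$ have an adapted sequence, and let $(x_n)$ be any sequence in $A$. Then there are disjoint infinite sets $I_1,I_2,I_3\subset\mathbb N$ and unitaries $u_{j\nu}\in A$ $(j\le3,\ \nu\le k)$, independent of $n$, such that*
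$$x_n=\sum_{j=1}^3\sum_{\nu=1}^ku_{j\nu}\,b_{j\nu n}\,u_{j\nu}^*,\qquad b_{j\nu n}\in A^{I_j},\qquad\|b_{j\nu n}\|\le\Lambda_n\|x_n\|. \tag{3}$$
*Moreover $u_{j\nu}\in A^{I_{j'}}$ whenever $j'\neq j$.*

**Proof.** We build the three families of unitaries in turn. Each modification of one family disturbs what has already been obtained. The family modified just before will absorb this disturbance exactly.

We first fix some numbers that do not depend on $A$ or on $(x_n)$. Let
$$f_1=f_2=f_3=1,\qquad m_t=f_t+2^{f_t},\qquad f_{t+3}=f_t+m_t+1.$$
Starting from $\varepsilon_1=1/4$ and $C_0=1$, put
$$C_t=\max\{C_{t-1},\,C(f_t,\varepsilon_t)\},\qquad\varepsilon_{t+1}=2^{-t-2}(kC_t)^{-1}.$$

Next choose positive integers $s_t$ with $s_{t+1}>s_t+m_t$. We take them so large that, with $A_t=A^{(s_t,\infty)}$, each $x_n$ with $n\le t$ lies within $2^{-t}C_{t+1}^{-1}\|x_n\|$ of an element of $A_t$. Taking differences of these approximants, we can write, for each $n$,
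$$x_n=\sum_{t\ge n}y_t,\qquad y_t\in A_t,\qquad\sum_{t\ge n}C_t\|y_t\|\le4C_n\|x_n\|. \tag{4}$$

Define
$$T_t=(s_t,s_t+m_t],\qquad F_t=\{s_t\}\cup F_{t-3}\cup T_{t-3},$$
where sets of index $\le0$ are empty. Then $|F_t|=f_t$. The set $F_t\cup T_t$ is the union of the disjoint blocks $\{s_r\}\cup T_r$ with $r\le t$ and $r\equiv t\pmod 3$.

Let $v_{t,\nu}$ be the unitaries given by Corollary 5 for $F_t,T_t,\varepsilon_t$. Set $u_{t,\nu}=1$ for $t\le0$, and $u_{t,\nu}=v_{t,\nu}u_{t-3,\nu}$ for $t\ge1$. Thus
$$u_{t,\nu}\in Q_{F_t\cup T_t}\subset A_{t+1},\qquad u_{t-3,\nu}\in Q_{F_t}.$$
Give $A^k$ the maximum norm and define $\Phi_t:A^k\to A$ by $\Phi_t(b)=\sum_\nu u_{t,\nu}b_\nu u_{t,\nu}^*$. Clearly $\|\Phi_t-\Phi_{t-3}\|\le2k\varepsilon_t$.

If $y$ commutes with $D_{T_t}$, let $\Psi_t(y)\in A^k$ be the tuple $(\beta_\nu)$ given by Corollary 5. Its entries commute with $Q_{F_t}$, and in particular with $u_{t-3,\nu}$. Hence
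$$\Phi_t(\Psi_t(y))=y,\qquad\|\Psi_t(y)\|\le C_t\|y\|. \tag{5}$$
If in addition $y\in A_{t+2}$, then $\Psi_t(y)\in A_{t+2}^k$.

Now fix $n$. Put $b_t=0$ for $t<n$, and for $t\ge n$ define recursively
$$e_{t+1}=(\Phi_{t+1}-\Phi_{t-2})(b_{t-2}),\qquad c_t=\Psi_t(y_t-e_{t+1}),\qquad b_t=b_{t-3}+c_t .$$
We check by induction that this makes sense and that $b_t\in A_{t+2}^k$.

The entries of $b_{t-2}$ lie in $A_t$, so they commute with $D_{T_t}$. The unitaries $u_{t+1,\nu}$ and $u_{t-2,\nu}$ lie in $Q_{F_{t+1}\cup T_{t+1}}\subset A_{t+2}$. They also commute with $D_{T_t}$, because $F_{t+1}\cup T_{t+1}$ is disjoint from $T_t$. Hence $y_t-e_{t+1}$ commutes with $D_{T_t}$ and belongs to $A_{t+2}$. So $c_t$ is defined, and $c_t,b_t\in A_{t+2}^k$.

Set $e_n=0$. By (5),
$$\Phi_t(b_t)-\Phi_{t-3}(b_{t-3})=y_t-e_{t+1}+e_t .$$
Summing from $n$ to $r$ gives
$$\Phi_{r-2}(b_{r-2})+\Phi_{r-1}(b_{r-1})+\Phi_r(b_r)=\sum_{t=n}^ry_t-e_{r+1}. \tag{6}$$
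The choice of $\varepsilon_{t+1}$ gives
$$\|c_t\|\le C_t\|y_t\|+2^{-t-1}\sum_{n\le t'<t}\|c_{t'}\|.$$
Summing this over $n\le t\le r$ and using (4), we find $\sum_t\|c_t\|\le8C_n\|x_n\|$.

Consequently $e_t\to0$. Moreover, as $t\to\infty$ with $t\equiv j\pmod3$, the unitaries $u_{t,\nu}$ converge to some $u_{j\nu}$ and the tuples $b_t$ converge to some $(b_{j\nu n})_\nu$. Passing to the limit in (6) gives the identity and the estimate in (3), with $\Lambda_n=8C_n$.

It remains to check the commutation relations. Put $I_j=\{s_r:r\equiv j\pmod 3\}$, and let $r\equiv t\pmod 3$. If $r\le t$, the entries of $c_t$ commute with $Z_{s_r}$ because $s_r\in F_t$. If $r\ge t+3$, they do so because they lie in $A_{t+2}$. Thus $b_{j\nu n}\in A^{I_j}$. The last assertion follows from $u_{t,\nu}\in Q_{F_t\cup T_t}$. ∎

The next two lemmas bring a factor with property $\Gamma$ within reach of Theorem 6. The first is a simple form of a construction in [CPSS].

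**Lemma 7.** *Let $M$ have property $\Gamma$ and let $(x_n)$ be a sequence in $M$. There is a unital $C^*$-subalgebra $A\subset M$ with an adapted sequence, whose weak closure contains every $x_n$.*

**Proof.** Let $P\subset M$ be a finite dimensional unital subfactor. Consider a symmetry of trace zero that almost commutes with the matrix units of $P$. Averaging over $U(P)$ shows that it is $\|\cdot\|_2$-close to the $II_1$ factor $P'\cap M$. By functional calculus, it is then close to a symmetry of trace zero in $P'\cap M$. In particular $P'\cap M$ has property $\Gamma$.

We can therefore choose, one after the other, commuting copies $Q_q$ of $M_2(\mathbb C)$ such that $\|Z_qx_n-x_nZ_q\|_2\le2^{-q}$ for $n\le q$. Let $A$ be the norm closure of $\bigcup_sM^{(s,\infty)}$.

The maps $x\mapsto(x+Z_qxZ_q)/2$ are commuting trace preserving conditional expectations. For $s\ge n$, their infinite product over $q>s$ sends $x_n$ to an element of $M^{(s,\infty)}$. This element has norm at most $\|x_n\|$ and is within $2^{-s}$ of $x_n$ in $\|\cdot\|_2$. ∎

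Let $\mathrm{rk}(x)$ denote the trace of the support of $x$. This quantity is subadditive, also for convergent series, and $\mathrm{rk}(axb)\le\mathrm{rk}(x)$. The second lemma is a version of Saitô's Lusin theorem [Sa], obtained by iterating the splitting in [P, Lemma 11].

**Lemma 8.** *Let $A\subset M$ be a unital $C^*$-subalgebra, let $h$ be a self-adjoint element of its weak closure, and let $\eta>0$. There is a self-adjoint $a\in A$ with $\|a\|\le2\|h\|$ and $\mathrm{rk}(h-a)\le\eta$.*

**Proof.** Assume $\|h\|=1$ and put $h_0=h$. Suppose that $h_m$ is self-adjoint, lies in the weak closure of $A$, and has norm at most $2^{-m}$. By Kaplansky's density theorem there is a self-adjoint $a_m\in A$ with $\|a_m\|\le2^{-m}$ and with $\|h_m-a_m\|_2$ as small as we wish. Cutting the spectrum of $h_m-a_m$ at $\pm2^{-m-1}$, we can thus arrange that
$$h_m-a_m=h_{m+1}+z_m,\qquad\|h_{m+1}\|\le2^{-m-1},\qquad\mathrm{rk}(z_m)\le2^{-m-1}\eta .$$
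Take $a=\sum a_m$. Then $h-a=\sum z_m$. ∎

**Proof of Theorem 2.** Call $h=h^*\in M$ *diffuse* if its spectral distribution has no atoms. In that case $h\otimes1-1\otimes h^{op}$ has trivial kernel, so it is invertible in $E$. This has two consequences.

(a) Exactly one inner derivation takes a prescribed value at $h$.

(b) A derivation that vanishes at $h$ vanishes on the commutant of $h$. (Apply it to $hx=xh$.)

Fix a diffuse $h_0$. By (a) we may assume $\delta(h_0)=0$. Let $x=x^*\in M$, and let $A$ be given by Lemma 7 for $x$ and $h_0$. For each infinite $I\subset\mathbb N$, the element $h_I=\sum_{q\in I}3^{-q}Z_q$ is diffuse.

Subtract an inner derivation from $\delta$ to obtain $\delta'$ with $\delta'(h_{\mathbb N})=0$. By (b), $\delta'(h_I)=0$ for every infinite $I$. By (b) again, $\delta'$ vanishes on every such $A^I$. Theorem 6 now shows that $\delta'$ vanishes on $A$.

If $z=z^*$ has support $p$, then $z=pz$, so that
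$$\delta'(z)=(p\otimes1)\delta'(z)+(1\otimes z^{op})\delta'(p).$$
Hence the range projection of $\delta'(z)$ has trace at most $2\,\mathrm{rk}(z)$. By Lemma 8, $\delta'$ vanishes on the weak closure of $A$, which contains $x$ and $h_0$. The inner derivation $\delta-\delta'$ thus vanishes at $h_0$, so it is zero by (a). We conclude that $\delta(x)=0$. ∎

We now turn to Theorem 1. Fix a homomorphism $\varphi:U(M)\to H$ with $H$ separable. By Guran's theorem [G], $H$ embeds in a product of separable metrizable groups, so we may assume that $H$ is metrizable. We will use separability only in the following form.

$(*)$ *For every uncountable family $(g_t)$ in $U(M)$ and every neighborhood $V$ of $1$ in $H$, there are $t\ne t'$ with $\varphi(g_t^{-1}g_{t'})\in V$.*

Call a sequence $(g_n)$ in $U(M)$ *null* if $\varphi(g_n)\to1$. The null sequences form a group, which is stable under conjugation by any *fixed* unitary.

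We first treat unitaries of small support. The argument is adapted from that of Kittrell and Tsankov [KT] for full groups, and it does not use property $\Gamma$.

**Lemma 9.** *For every neighborhood $V$ of $1$ in $H$ there is $\eta>0$ such that $\mathrm{rk}(u-1)\le\eta$ implies $\varphi(u)\in V$.*

**Proof.** For a projection $e$, let $G(e)=\{u\in U(M):u-1\in eMe\}$. We claim that for every $V$ and every $e\neq0$, there is a nonzero projection $f\le e$ with $\varphi(G(f))\subset V$.

Take orthogonal nonzero projections $e_n\le e$. Apply $(*)$ to the symmetries $1-2p_t$, where $(p_t)_{0\le t\le1/2}$ is an increasing family of projections under $e_n$ with $\tau(p_t)=t\tau(e_n)$. We obtain nonzero projections $f_n\le e_n$ such that $\tau(f_n)\le\tau(e_n)/2$ and the sequence $s_n=1-2f_n$ is null.

If the claim fails, choose $u_n\in G(f_n)$ with $\varphi(u_n)\notin V$. By Broise's theorem ([Br], [DT, Corollary 3.2]), every unitary in a $II_1$ factor is a product of $32$ symmetries of trace zero. So $u_n$ is a product of $32$ elements $1-2r$ with $r\le f_n$ and $\tau(r)=\tau(f_n)/2$.

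Split such an $r$ into halves $r',r''$, and take a projection $g\le e_n-r$ of trace $\frac34\tau(f_n)$. Then
$$1-2r=(1-2(r'+g))(1-2(r''+g)),$$
and both factors are conjugate to $s_n$ in $G(e_n)$. Thus $u_n=\prod_{\mu=1}^{64}w_{\mu n}s_nw_{\mu n}^*$ with $w_{\mu n}\in G(e_n)$. Since the $e_n$ are orthogonal, we may replace $w_{\mu n}$ by the fixed unitary $\prod_mw_{\mu m}$. Hence $(u_n)$ is null. This contradiction proves the claim.

Let $(V_n)$ be a decreasing basis of neighborhoods of $1$ in $H$. By the claim there are nonzero projections $f_1\ge f_2\ge\cdots$ with $\tau(f_{n+1})\le\tau(f_n)/2$ and $\varphi(G(f_n))\subset V_n$.

If the lemma fails, there are $u_n\in G(r_n)$ with $\varphi(u_n)\notin V$ and $\tau(r_n)\le\tau(f_n)/2$. The projections $\bar r_n=\bigvee_{m\ge n}r_m$ decrease to $0$, and
$$\tau(\bar r_n-\bar r_{n+1})\le\tau(r_n)\le\tau(f_n-f_{n+1}).$$
So there is a single unitary $w$ with $w(\bar r_n-\bar r_{n+1})w^*\le f_n-f_{n+1}$ for all $n$. Then $wu_nw^*\in G(f_n)$. It follows that $(u_n)$ is null, again a contradiction. ∎

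To use Theorem 6 inside a group, we must turn sums into products. The next lemma does this with alternating scalar and diagonal factors, as in [P]. Its proof is the linear combination of unitaries method with oblivious amplitude amplification, which we borrow from quantum computation [BCC].

**Lemma 10.** *Let $c_1,\dots,c_L\in\mathbb C$ and $l\ge L+3$. There are unitaries $\alpha_0,\dots,\alpha_d\in M_l(\mathbb C)$ and signs $\kappa_1,\dots,\kappa_d$ with the following property. Suppose that $g_1,\dots,g_L$ are unitaries in a $C^*$-algebra and that $w=\sum c_\mu g_\mu$ is unitary. Then the $l\times l$ matrix $D=\mathrm{diag}(g_1,\dots,g_L,1,\dots,1)$ satisfies*
$$\mathrm{diag}(w,1,\dots,1,w^*)=\alpha_0D^{\kappa_1}\alpha_1\cdots D^{\kappa_d}\alpha_d .$$

**Proof.** Choose an even $r>0$ such that $\theta=\pi/(4r+2)$ satisfies $\sin\theta\sum|c_\mu|\le1$. There are unit vectors $\xi,\eta\in\mathbb C^{l-1}$ with $\eta_\mu\xi_\mu=c_\mu\sin\theta$ for $\mu\le L$, and $\eta_\mu\xi_\mu=0$ for $\mu>L$. (Use the coordinate $L+1$ to normalize $\xi$, and the coordinate $L+2$ to normalize $\eta$.)

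Let $\alpha$ be a unitary with first row $\eta$, and let $\alpha'$ be a unitary with first column $\xi$. Extend both by $1$ in the last coordinate. Put
$$U=\alpha D\alpha',\qquad P=e_{11},\qquad J=1-2P,\qquad K=UPw^*.$$
Then $K^*K=P$, $KK^*=UPU^*$ and $PK=(\sin\theta)P$. Hence $K=(\sin\theta)P+(\cos\theta)K'$, where $PK'=0$ and $K'^*K'=P$.

Regard $K',P$ as an orthonormal basis of a real plane. Left multiplication by $P$ and by $KK^*$ preserves this plane. These two maps act on it as the orthogonal projections onto the lines through $P$ and $K$ respectively. So $-UJU^*J=(2KK^*-1)(1-2P)$ acts as the rotation by $2\theta$ from $K'$ towards $P$. Since $r$ is even and $(2r+1)\theta=\pi/2$, we get $(UJU^*J)^rK=P$.

Thus the unitary $U'=(UJU^*J)^rU$ satisfies $U'P=Pw$. It also acts as the identity on the last coordinate. So it has the block form $\mathrm{diag}(w,U'',1)$. If $\Sigma$ is the transposition of the first and last coordinates, then
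$$U'\Sigma U'^*\Sigma=\mathrm{diag}(w,1,\dots,1,w^*),$$
and the left side is a product of the required form. ∎

From now on we set $L=48k+1$.

**Proposition 11.** *Suppose that $M=M_l(N)$ with $l\ge L+3$, and that $A\subset N$ is a unital $C^*$-subalgebra with an adapted sequence. If $w_n\in U(A)$ and $\|w_n-1\|\to0$, then the sequence $\mathrm{diag}(w_n,1,\dots,1,w_n^*)$ has a null subsequence.*

**Proof.** After passing to a subsequence, $\Lambda_n\|w_n-1\|\to0$. Apply Theorem 6 to $x_n=w_n-1$. Then $\|b_{j\nu n}\|\to0$.

For $g\in U(N)$ put $\psi(g)=\varphi(\mathrm{diag}(g,1,\dots,1))$. Let $X_{jn},Z_{jn}$ denote $X_q,Z_q$ when $q$ is the $n$-th element of $I_j$, and put $Y_{jn}=iX_{jn}Z_{jn}$. By $(*)$ there are $\theta_{jn},\theta'_{jn}\in(0,1)$ such that
$$g_{jn}=\exp(i\theta_{jn}Z_{jn}),\qquad h_{jn}=\exp(i\theta'_{jn}Y_{jn})$$
satisfy $\psi(g_{jn})\to1$ and $\psi(h_{jn})\to1$. Put $\lambda_{jn}=4i\sin\theta_{jn}\sin\theta'_{jn}$.

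We keep these data fixed and pass to a further subsequence of $(w_n)$, together with the corresponding $b_{j\nu n}$. In this way we can ensure that the series
$$a_{j\nu}=\sum_m\lambda_{jm}^{-1}\,b_{j\nu m}X_{jm}$$
converge in norm. Since $b_{j\nu m}\in A^{I_j}$, the $m$-th term commutes with $Z_{jn}$ if $m\ne n$, and anticommutes with it if $m=n$. Hence
$$a_{j\nu}g_{jn}-g_{jn}a_{j\nu}=2i\sin\theta_{jn}\;\lambda_{jn}^{-1}\,b_{j\nu n}X_{jn}Z_{jn}.$$
Multiply on the right by $h_{jn}-h_{jn}^*=2i\sin\theta'_{jn}\,Y_{jn}$. Since $X_{jn}Z_{jn}Y_{jn}=-i$, the result is exactly $b_{j\nu n}$. So (3) becomes
$$w_n=1+\sum_{j,\nu}u_{j\nu}\,(a_{j\nu}g_{jn}-g_{jn}a_{j\nu})\,(h_{jn}-h_{jn}^*)\,u_{j\nu}^* . \tag{7}$$
This also holds for $n=\infty$ if we set $w_\infty=g_{j\infty}=h_{j\infty}=1$.

Write each $a_{j\nu}$ as a linear combination of four unitaries and expand (7). We obtain
$$w_n=\sum_{\mu=1}^Lc_\mu\gamma_{\mu n}\qquad(n\le\infty),$$
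where the scalars $c_\mu$ do not depend on $n$. Each $\gamma_{\mu n}$ is a fixed word in constant unitaries, $g_{jn}$ and $h_{jn}^{\pm1}$. Therefore $\psi(\gamma_{\mu n})\to\psi(\gamma_{\mu\infty})$.

The matrix $D_n=\mathrm{diag}(\gamma_{1n},\dots,\gamma_{Ln},1,\dots,1)$ is a product of fixed conjugates of the matrices $\mathrm{diag}(\gamma_{\mu n},1,\dots,1)$. So $\varphi(D_n)\to\varphi(D_\infty)$. By Lemma 10,
$$\varphi(\mathrm{diag}(w_n,1,\dots,1,w_n^*))\to\varphi(\mathrm{diag}(w_\infty,1,\dots,1,w_\infty^*))=1. \qquad ∎$$

**Proof of Theorem 1.** Suppose that $\varphi$ is not continuous. Then there are a neighborhood $V$ of $1$ in $H$ and unitaries $u_n$ such that $\|u_n-1\|_2\to0$ and $\varphi(u_n)\notin V^3$ for all $n$.

By Lemma 9, we can fix $l\ge L+3$ such that $\mathrm{rk}(u-1)\le1/l$ implies $\varphi(u)\in V$. Write $M=M_l(N)$. As noted in the proof of Lemma 7, $N$ has property $\Gamma$. Apply that lemma to $N$ and to the entries of all the $u_n$. We get $A\subset N$ with an adapted sequence such that every $u_n$ lies in the weak closure of $M_l(A)$.

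Let $p_n$ be the spectral projection of $u_n$ for the set $\{z:|z-1|\le\|u_n-1\|_2^{1/2}\}$. Then $\tau(1-p_n)\to0$, and the unitaries $u_np_n+1-p_n$ tend to $1$ in norm. For large $n$ they can be written as $2(1-ih_n)^{-1}-1$, where $h_n$ is self-adjoint, lies in the weak closure of $M_l(A)$, and $\|h_n\|\to0$.

By Lemma 8 there are self-adjoint $a_n\in M_l(A)$ with $\|a_n\|\to0$ and $\mathrm{rk}(h_n-a_n)\to0$. Put $v_n=2(1-ia_n)^{-1}-1$, a unitary of $M_l(A)$. Then $\|v_n-1\|\to0$, and the resolvent identity shows that $\mathrm{rk}(u_n-v_n)\to0$. In particular,
$$\varphi(v_n^*u_n)\in V\qquad\text{for large } n. \tag{8}$$

The unitary conjugates of $e_{11}-e_{ll}$ span the real space of Hermitian $l\times l$ matrices of trace zero. Choose a basis $q_1,\dots,q_{l^2-1}$ among them, and put $q_0=e_{11}$. Consider the map
$$(y_\mu)\longmapsto\exp(iq_0\otimes y_0)\prod_{\mu=1}^{l^2-1}\exp(iq_\mu\otimes y_\mu),\qquad y_\mu=y_\mu^*\in A,$$
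with values in the Banach Lie group $U(M_l(A))$. Its differential at $0$ is an isomorphism. By the inverse function theorem, for large $n$ the unitary $v_n$ is the image of a tuple $(y_{\mu n})_\mu$ that tends to $0$ in norm.

The factor with $\mu=0$ differs from $1$ by an element of rank at most $1/l$, so $\varphi$ maps it into $V$. Each factor with $\mu\ge1$ is a fixed conjugate of $\mathrm{diag}(w,1,\dots,1,w^*)$ with $w=\exp(iy_{\mu n})$. Applying Proposition 11 successively to these $l^2-1$ factors, we find a subsequence along which their product is null. So $\varphi(v_n)\in V^2$ for infinitely many $n$. With (8), this gives $\varphi(u_n)\in V^3$ for some $n$, a contradiction. ∎

**Corollary 12.** *Let $M$ be a $II_1$ factor with property $\Gamma$. Every action of the abstract group $U(M)$ by homeomorphisms of a compact metrizable space, or by isometries of a separable metric space, is jointly continuous.*

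**Proof.** In both cases the full group of such transformations is a separable metrizable topological group acting continuously, so Theorem 1 applies. ∎

We do not know whether a factor without property $\Gamma$ can satisfy the conclusion of Theorem 1. The factor $L(\mathbb F_2)\bar\otimes L(\mathbb F_2)$ is a natural test case. Also, the proof of Theorem 2 says nothing about higher degrees. Since all the $\ell^2$-Betti numbers of infinite inner amenable groups vanish [TD], the following seems reasonable.

**Conjecture.** If $M$ is a $II_1$ factor with property $\Gamma$, then $\beta_p^{(2)}(M)=0$ for every $p\ge2$ as well.

**References**

[AK] V. Alekseev and D. Kyed. Measure continuous derivations on von Neumann algebras and applications to $L^2$-cohomology. J. Operator Theory 73 (2015) 91–111.

[BBM] I. Ben Yaacov, A. Berenstein and J. Melleray. Polish topometric groups. Trans. Amer. Math. Soc. 365 (2013) 3877–3897.

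[BCC] D. Berry, A. Childs, R. Cleve, R. Kothari and R. Somma. Exponential improvement in precision for simulating sparse Hamiltonians. Proc. 46th ACM STOC (2014) 283–292.

[Br] M. Broise. Commutateurs dans le groupe unitaire d'un facteur. J. Math. Pures Appl. 46 (1967) 299–312.

[CPSS] E. Christensen, F. Pop, A. Sinclair and R. Smith. Hochschild cohomology of factors with property $\Gamma$. Ann. of Math. 158 (2003) 635–659.

[CS] A. Connes and D. Shlyakhtenko. $L^2$-homology for von Neumann algebras. J. Reine Angew. Math. 586 (2005) 125–168.

[D] J. Dixmier. Quelques propriétés des suites centrales dans les facteurs de type $II_1$. Invent. Math. 7 (1969) 215–225.

[DL] J. Dixmier and E. C. Lance. Deux nouveaux facteurs de type $II_1$. Invent. Math. 7 (1969) 226–234.

[DT] P. Dowerk and A. Thom. Bounded normal generation and invariant automatic continuity. Adv. Math. 346 (2019) 124–169.

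[FLN] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld and A. Samorodnitsky. Monotonicity testing over general poset domains. Proc. 34th ACM STOC (2002) 474–483.

[G] I. Guran. On topological groups close to being Lindelöf. Soviet Math. Dokl. 23 (1981) 173–175.

[HKSY] J. Huang, K. Kudaybergenov, F. Sukochev and B. Yan. Algebraic derivations and the first $L^2$-cohomology of free group factors. arXiv:2611.32121.

[KT] J. Kittrell and T. Tsankov. Topological properties of full groups. Ergodic Theory Dynam. Systems 30 (2010) 525–545.

[P] G. Pisier. Remarks on the similarity degree of an operator algebra. Internat. J. Math. 12 (2001) 403–414.

[PV] S. Popa and S. Vaes. Vanishing of the continuous first cohomology for $II_1$ factors. Int. Math. Res. Not. (2015) 3899–3907.

[R] H. Radjavi. Products of Hermitian matrices and symmetries. Proc. Amer. Math. Soc. 21 (1969) 369–372.

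[Sa] K. Saitô. Non-commutative extension of Lusin's theorem. Tôhoku Math. J. 19 (1967) 332–340.

[Sab] M. Sabok. Automatic continuity for isometry groups. J. Inst. Math. Jussieu 18 (2019) 561–590.

[TD] R. Tucker-Drob. Vanishing of $\ell^2$-Betti numbers for inner amenable groups. arXiv:2608.08150.

[Th] A. Thom. $L^2$-cohomology for von Neumann algebras. Geom. Funct. Anal. 18 (2008) 251–270.

[Ts] T. Tsankov. Automatic continuity for the unitary group. Proc. Amer. Math. Soc. 141 (2013) 3673–3680.
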